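\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Subconvexity for Selberg zeta functions and Weyl's law\\ on closed hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed hyperbolic surface of area $|M|$. At frequency $\lambda$ and time $T$, the geometric side of Selberg's trace formula is an oscillating sum over the closed geodesics of length $T+O(1)$. The triangle inequality beats the spectral bound $O(\lambda)$ for this sum only up to $T=2\log\lambda$, which is twice the Ehrenfest time. We prove the bound $O(\lambda^{7/10+\eps}e^{T/10})$ for $T\leq 3\log\lambda$, with no arithmetic or genericity assumption on $M$. It follows that for $\frac12<\sigma<1$ the Selberg zeta function satisfies
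\[
\frac{Z'}{Z}(\sigma+i\lambda)=O\left(|\lambda|^{\max\left(\frac52-3\sigma,\ \frac74(1-\sigma)\right)+\eps}\right),
\]
which improves the classical exponent $2(1-\sigma)$ throughout the strip. It also follows that the remainder in Weyl's law is at most $(|M|/6+o(1))\lambda/\log\lambda$, and that the wave group has no revival before three times the Ehrenfest time.
\end{abstract}

\tableofcontents

\section{Introduction}

This article studies cancellation in the sums over closed geodesics that govern the high-frequency spectrum of a closed hyperbolic surface. The main estimate needs the notation of the trace formula and appears in Section \ref{s.results}. Here we describe what it gives for the Selberg zeta function and for the eigenvalue counting function.

Let $M$ be a closed, connected, oriented surface of curvature $-1$ and area $|M|$. Write the eigenvalues of its Laplacian, with multiplicity, as $\frac14+r_j^2$ with $r_j\in[0,\infty)\cup i(0,\frac12]$. The \textbf{Selberg zeta function} is defined for $\operatorname{Re}s>1$ by
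\[
Z(s)=\prod_{\gamma}\prod_{k\geq0}\left(1-e^{-(s+k)\ell_\gamma}\right),
\]
where $\gamma$ runs over the primitive oriented closed geodesics and $\ell_\gamma$ is the length of $\gamma$. It extends to an entire function whose non-real zeros lie on the line $\operatorname{Re}s=\frac12$. The classical estimate to the right of this line, found in Chapter 2 of Hejhal's book \cite{hej76}, is
\begin{equation}\label{e.convex}
\frac{Z'}{Z}(\sigma+i\lambda)=O\left(|\lambda|^{2(1-\sigma)+\eps}\right),\qquad \tfrac12<\sigma<1 .
\end{equation}
The exponent interpolates linearly between $1$ at $\sigma=\frac12$ and $0$ at $\sigma=1$, so we call \eqref{e.convex} the \textbf{convexity bound}. The problem of sharpening it is discussed by Hashimoto in \cite{has21,has21b}. In \cite{has21} he obtained a smaller exponent for the modular group, using the arithmetic description of its length spectrum. We know of no such result for a non-arithmetic closed surface. Our first theorem gives one for every closed surface.

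\begin{theorem}\label{t.zeta}
Fix $\sigma\in(\frac12,1)$ and $\eps>0$. Then, as $|\lambda|\to\infty$,
\[
\frac{Z'}{Z}(\sigma+i\lambda)=
\begin{cases}
O\left(|\lambda|^{\frac52-3\sigma+\eps}\right)&\text{if }\frac12<\sigma\leq\frac35,\\[1mm]
O\left(|\lambda|^{\frac74(1-\sigma)+\eps}\right)&\text{if }\frac35\leq\sigma<1.
\end{cases}
\]
\end{theorem}

Next, let $N(\lambda)$ be the number of eigenvalues not exceeding $\frac14+\lambda^2$. \textbf{Weyl's law} holds in the form
\[
N(\lambda)=\frac{|M|}{4\pi}\lambda^2+O\left(\frac{\lambda}{\log\lambda}\right),
\]
see \cite{hej76}, \cite{ran78} and, for variable curvature, \cite{ber77}. The proofs estimate the geodesic terms by their absolute values. With the extremal test functions of Beurling and Selberg, that approach gives the constant $|M|/4+o(1)$ in the remainder (see Remark \ref{r.quarter}). For the modular surface, Sarnak \cite{sar02} used the Kuznetsov formula to halve the width of the spectral windows that can be analysed. That tool is not available on a general surface, for which we prove the following.

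\begin{theorem}\label{t.weyl}
We have
\[
\limsup_{\lambda\to\infty}\frac{\log\lambda}{\lambda}\left|N(\lambda)-\frac{|M|}{4\pi}\lambda^2\right|\leq\frac{|M|}{6}.
\]
\end{theorem}

\begin{corollary}\label{c.mult}
As $j\to\infty$, the eigenvalue $\frac14+r_j^2$ has multiplicity at most $(|M|/3+o(1))\,r_j/\log r_j$, and $r_{j+1}-r_j\leq(2\pi/3+o(1))/\log r_j$.
\end{corollary}

Theorem \ref{t.zeta} gains a power of $\lambda$, whereas Theorem \ref{t.weyl} gains only a constant factor. We do not prove that the remainder is $o(\lambda/\log\lambda)$. All the results of this introduction are deduced from Theorem \ref{t.main} at the end of Section \ref{s.results}.

\subsection{An important comparison: quantized cat maps}

At frequency $\lambda$, the \textbf{Ehrenfest time} of $M$ is $\log\lambda$. Both \eqref{e.convex} and the constant $|M|/4$ reflect control of the wave trace up to twice this time. Hyperbolicity alone cannot give more. Indeed, along suitable values of Planck's constant, a quantized hyperbolic automorphism of the torus becomes a scalar operator after twice the Ehrenfest time \cite{bdb00}. These \textbf{revivals} produce very large multiplicities and scarred eigenstates \cite{fnd03}. For nonlinear Anosov maps, Faure \cite{fau07} proved that the trace formula stays valid up to any multiple of the Ehrenfest time, which leaves the question of whether the periodic orbit terms cancel. On a hyperbolic surface they do.

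Write $\widehat\varphi(r)=\int\varphi(t)e^{irt}dt$. A revival at time $T$ would make the following sum of order $\lambda$.

\begin{corollary}\label{c.revival}
Fix $\eps>0$ and a smooth function $\varphi$ supported in $[-2,2]$. Uniformly for $3\leq T\leq(3-\eps)\log\lambda$,
\[
\sum_{r_j\geq0}\widehat\varphi(\lambda-r_j)e^{-iTr_j}=O\left(\lambda^{1-\eps/11}\right).
\]
\end{corollary}

\section{Statement of the main results}\label{s.results}

We fix notation in Subsection \ref{ss.setting} and recall the trace formula in Subsection \ref{ss.selberg}. Subsection \ref{ss.main} contains the main estimate and the proofs of its consequences.

\subsection{General setting}\label{ss.setting}

Write $M=\Gamma\backslash\mathbb{H}^2$, where $\Gamma\subset G=\mathrm{SL}_2(\R)$ is a cocompact lattice containing $-\Id$. Oriented closed geodesics, primitive or not, correspond to conjugacy classes of elements of $\Gamma$ with trace greater than $2$. For such a geodesic $\gamma$, let $\ell^0_\gamma$ be the length of the underlying primitive geodesic. Summing over all of them, we set
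\[
\cW(F)=\sum_\gamma\frac{\ell_\gamma^0}{2\sinh(\ell_\gamma/2)}F(\ell_\gamma).
\]
We write $X\ll Y$ for $X=O(Y)$, and $X\asymp Y$ when $X\ll Y\ll X$. We shall use the classical bounds (see \cite{hej76})
\begin{equation}\label{e.counts}
\sum_{\ell_\gamma\leq T}\ell^0_\gamma\ll e^T,\qquad \#\{j: r_j\in[r,r+1]\}\ll 1+r\qquad(T,r\geq0).
\end{equation}

\subsection{Selberg's trace formula}\label{ss.selberg}

\begin{theorem}[Selberg; see \cite{hej76}, Chapter 1]\label{t.selberg}
For every even $g\in C_c^\infty(\R)$,
\[
\sum_j\widehat g(r_j)=\frac{|M|}{4\pi}\int_\R\widehat g(r)\,r\tanh(\pi r)\,dr+\cW(g).
\]
\end{theorem}

Let $\varphi$ be smooth and supported in $[-2,2]$. For $T\geq0$ and $\lambda\geq1$ define
\[
W_\varphi(T,\lambda)=\cW(F),\qquad F(t)=\varphi(t-T)e^{i\lambda t}.
\]
By \eqref{e.counts} we have the \textbf{trivial bound}
\begin{equation}\label{e.trivial}
W_\varphi(T,\lambda)\ll e^{T/2}.
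\end{equation}
For $T\geq3$, apply Theorem \ref{t.selberg} to $F(t)+F(-t)$. The function $\widehat F(r)=e^{iT(\lambda+r)}\widehat\varphi(\lambda+r)$ decays rapidly away from $r=-\lambda$. Moreover $\int r\widehat F(r)dr=0$, since $F$ vanishes near $0$. So the integral term is $O(1)$, and uniformly in $T\geq3$,
\begin{equation}\label{e.dual}
W_\varphi(T,\lambda)=\sum_{r_j\geq0}\widehat\varphi(\lambda-r_j)e^{iT(\lambda-r_j)}+\sum_{r_j\notin\R}\left(\widehat F(r_j)+\widehat F(-r_j)\right)+O(1).
\end{equation}
The first sum is $O(\lambda)$ by \eqref{e.counts}, and the second is $O(e^{T/2}\lambda^{-10})$. This gives the \textbf{spectral bound}
\begin{equation}\label{e.spectral}
W_\varphi(T,\lambda)\ll\lambda\qquad(0\leq T\leq3\log\lambda).
\end{equation}

\subsection{Cancellation beyond twice the Ehrenfest time}\label{ss.main}

The bounds \eqref{e.trivial} and \eqref{e.spectral} meet at $T=2\log\lambda$. Our main theorem improves both of them when $T/\log\lambda$ stays in a compact subset of $(\frac74,3)$.

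\begin{theorem}\label{t.main}
Fix $\eps>0$. For $\lambda\geq1$ and $0\leq T\leq3\log\lambda$,
\[
W_\varphi(T,\lambda)\ll\lambda^{7/10+\eps}e^{T/10}.
\]
The constant depends only on $M$, on $\eps$ and on bounds for finitely many derivatives of $\varphi$.
\end{theorem}

The proof is completed in Section \ref{s.main}. We now derive the results of the introduction. Fix $\varphi_0\in C_c^\infty((-1,1))$ such that $\sum_{k\in\mathbb{Z}}\varphi_0(t-k)=1$.

\begin{proof}[Proof of Theorem \ref{t.zeta}]
By complex conjugation we may take $s=\sigma-i\lambda$ with $\lambda>1$. For $\sigma>1$ the Euler product gives
\[
\frac{Z'}{Z}(s)=\sum_{k\geq0}\cW(F_k),\qquad F_k(t)=\varphi_0(t-k)e^{-(s-\frac12)t}.
\]
Here $\cW(F_k)=e^{-(\sigma-\frac12)k}W_\varphi(k,\lambda)$ with $\varphi(t)=\varphi_0(t)e^{-(\sigma-\frac12)t}$.

Fix an integer $K\geq3$ and apply \eqref{e.dual} to the terms with $k>K$. Once the non-real $r_j$ are removed, the $k$-th term is entire in $s$ and is $O(\lambda e^{-(\sigma-\frac12)k})$. The resulting series therefore converges locally uniformly for $\sigma>\frac12$ and $\lambda>1$. Put $\psi=\sum_{k\geq1}\varphi_0(\cdot-k)$. For a non-real $r_j$ and $z=s-\frac12\pm ir_j$, the removed terms add up to
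\[
\int\psi(t-K)e^{-zt}dt=\frac1z\int\psi'(t-K)e^{-zt}dt .
\]
The right-hand side is holomorphic for $\lambda>1$, and it is $O(e^{K/2}\lambda^{-10})$ when $\frac12<\sigma<1$. By analytic continuation, this decomposition of $Z'/Z$ holds for all $\sigma>\frac12$.

Now take $K=\lfloor3\log\lambda\rfloor$, and use \eqref{e.trivial}, \eqref{e.spectral} and Theorem \ref{t.main} for $k\leq K$. We obtain
\[
\frac{Z'}{Z}(s)\ll1+\sum_{k\geq0}e^{-(\sigma-\frac12)k}\min\left(e^{k/2},\ \lambda^{7/10+\eps}e^{k/10},\ \lambda\right).
\]
Up to a factor $\lambda^\eps$, the summand is largest at $e^k=\lambda^{7/4}$ or at $e^k=\lambda^3$. Its values there are $\lambda^{\frac74(1-\sigma)}$ and $\lambda^{\frac52-3\sigma}$, and it decays geometrically beyond the second point. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

For Theorem \ref{t.weyl} we insert the Beurling--Selberg functions in the trace formula, as Goldston and Gonek \cite{gg07} did in the explicit formula for the Riemann zeta function. Let $V(t)=\pi t(1-|t|)\cot(\pi t)+|t|$ for $|t|<1$ and $V(t)=0$ otherwise. This function is continuous on $\R$ and smooth on $[0,1]$. Set
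\[
g_\pm(t)=\frac{\sin\lambda t}{\pi t}V\left(\frac tT\right)\pm\frac{\cos\lambda t}{T}\max\left(1-\frac{|t|}{T},0\right),\qquad e_\pm=\widehat{g_\pm}-\mathbf 1_{[-\lambda,\lambda]}.
\]
By Lemma 5 and Theorem 6 of \cite{vaa85}, for real $r$,
\begin{equation}\label{e.vaaler}
0\leq\pm e_\pm(r)\ll\left(1+T\big||r|-\lambda\big|\right)^{-2},\qquad\int_\R e_\pm=\pm\frac{2\pi}{T}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.weyl}]
Take $T=(3-\eps)\log\lambda$ with $0<\eps<1$. Fix an even real $m\in C_c^\infty(\R)$ with $\widehat m\geq0$ on $\R$ and $\widehat m(0)=1$. We apply Theorem \ref{t.selberg} to $\tilde g_\pm=g_\pm*\lambda^2m(\lambda^2\cdot)$, whose transform is $\widehat{g_\pm}(r)\widehat m(r/\lambda^2)$.

\emph{The spectral side.} For $|r|\leq2\lambda$ we have $\widehat m(r/\lambda^2)=1+O(\lambda^{-2})$. For non-real $r_j$, one integration by parts on $1\leq|t|\leq T$ gives $\widehat{g_\pm}(r_j)\ll\log\lambda+e^{T/2}/\lambda\ll\lambda^{1/2}$. So, up to $O(\lambda^{1/2})$, the spectral side is at least $N(\lambda)$ for $\tilde g_+$ and at most $N(\lambda)$ for $\tilde g_-$.

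\emph{The integral term.} The function $\widehat m(r/\lambda^2)\,r\tanh(\pi r)$ is $O(\lambda^2)$, and it also equals $\lambda+O(1+||r|-\lambda|)$. Use the first estimate for $|r|>\lambda^2$ and the second for $|r|\leq\lambda^2$. By \eqref{e.vaaler}, the integral term is
\[
\frac{|M|}{4\pi}\lambda^2\pm\frac{|M|\lambda}{2T}+O(\log\lambda).
\]

\emph{The geodesic term.} The lengths $\ell_\gamma$ are bounded away from $0$. So on the length spectrum we can write $\tilde g_\pm(t)=\operatorname{Re}(e^{i\lambda t}\Phi(t))$, where $\Phi$ is smooth, is supported in $(0,T+1)$, and $\Phi,\Phi',\Phi''$ have bounded $L^1$ norms on unit intervals. Choose $\varphi$ equal to $1$ on $[-1,1]$. Fourier inversion gives
\[
\Phi(t)\varphi_0(t-k)=\varphi(t-k)\int c_k(\xi)e^{i\xi t}d\xi,\qquad c_k(\xi)\ll(1+|\xi|)^{-2}.
\]
We use Theorem \ref{t.main} for $|\xi|\leq\lambda/2$, and otherwise the trivial bound, which holds at all real frequencies. This yields
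\[
\cW(\tilde g_\pm)\ll\sum_{0\leq k\leq T+2}\left(\lambda^{7/10+\eps/20}e^{k/10}+\lambda^{-1}e^{k/2}\right)\ll\lambda^{1-\eps/20}.
\]

Altogether $|N(\lambda)-\frac{|M|}{4\pi}\lambda^2|\leq\frac{|M|\lambda}{2T}+O(\lambda^{1-\eps/20})$. Let $\lambda\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{remark}\label{r.quarter}
With \eqref{e.trivial} in place of Theorem \ref{t.main}, the same proof works for $T=(2-\eps)\log\lambda$ and gives the constant $|M|/4$.
\end{remark}

\begin{proof}[Proof of Corollaries \ref{c.mult} and \ref{c.revival}]
A multiplicity is a jump of $N$, so it is at most twice the bound on the remainder. If $r_j<r_{j+1}$, then $N$ is constant on $[r_j,r_{j+1})$, so $\frac{|M|}{4\pi}(r_{j+1}^2-r_j^2)$ obeys the same bound. Corollary \ref{c.revival} follows from \eqref{e.dual} and Theorem \ref{t.main}.
\end{proof}

\section{Heuristics and proof outline}

We first explain informally where the cancellation comes from. We then state the three intermediate results on which the proof rests.

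\subsection{Heuristics}

Nothing in this subsection is used in the proofs. Cut a closed geodesic into a long arc $b$ and a short arc $a$, of lengths $\log B$ and $\log A$, with $B<\lambda^2$ and $A<\lambda$. The interaction of the arcs depends on $b$ only through two boundary points $x,y$, which matter at resolution $1/\lambda$. Because $B<\lambda^2$, the pairs $(x,y)$ that occur lie on a few products of sparse sets. On a small piece of such a product, the Cauchy--Schwarz inequality leads to the sums
\[
K(q,q')=\sum_x\left(\frac{1+xq}{1+xq'}\right)^{2i\lambda},
\]
where $q$ and $q'$ are the images of the same point $y$ under two short arcs. Because $A<\lambda$, these pairs $(q,q')$ occupy a thin subset of the plane. We would recover only the spectral bound if $|K|^2$ were concentrated on that subset, so the task is to exclude this.

If $x$ stays in a short interval, $|K|$ varies slowly along certain curves in the $(q,q')$-plane. Moving along such a curve amounts to moving two points of $\Gamma\backslash G$ by the same horocycle flow. This shears the pair out of the thin set, unless the two points stay together for the whole motion. In that case they were already close at a coarser scale, where we can split the sum into shorter intervals and repeat the argument. At the coarsest scale only the diagonal $q=q'$ remains, and it carries little of $|K|^2$ because the points $x$ are sparse.

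For a cat map the analogous motion is a translation of the torus. It has no shear, and the argument gives nothing.

\subsection{Proof strategy}\label{ss.strategy}

Fix $\eps\in(0,\frac1{10})$. Theorem \ref{t.main} follows from \eqref{e.trivial} if $e^T\leq\lambda^{7/4+\eps}$, and from \eqref{e.spectral} if $e^T\geq\lambda^{3-\eps}$. From now on we assume that $\lambda$ is large and that $\lambda^{7/4+\eps}\leq e^T\leq\lambda^{3-\eps}$. We set $\omega=2\lambda$, $\alpha=\frac12-\eps$, $\kappa=10^{-3}$ and
\begin{equation}\label{e.param}
H=\lambda^\eps,\qquad\eta=\left(\frac{He^T}{\lambda^3}\right)^{2/5},\qquad A=\frac{\lambda\eta^2}{H},\qquad D=\lambda\eta^{1/2},\qquad B=\lambda D.
\end{equation}
Then $AB=e^T$, $\lambda^{-1/2}\leq\eta\leq1$ and $\lambda^{\eps/2}\leq A\leq\lambda\leq B$. Implied constants may depend on $\Gamma$, on $\eps$ and on the constants $C,C_0$ appearing in the statements.

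The norm of a matrix is the largest modulus of its entries. We write
\[
u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad v(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad d(R)=\begin{pmatrix}R^{1/2}&0\\0&R^{-1/2}\end{pmatrix}.
\]
The map $h\mapsto d(R)hd(R)^{-1}$ multiplies $h_{12}$ by $R$ and divides $h_{21}$ by $R$. A \textbf{coset} is a set $g_1\Gamma g_2$ with $g_1,g_2\in G$. A finite family $P$ of points of $[-\kappa,\kappa]$, with repetitions allowed, is \textbf{sparse} if every interval of length $1/D$ contains at most $C_0$ of its members. In particular $\#P\ll D$.

Theorem \ref{t.main} will be reduced to the following mean square estimate.

\begin{proposition}\label{p.product}
Let $\cA$ be a subset of a coset. Suppose each $a\in\cA$ has the form $a=v(p_a)d(R_a)u(q_a)$, with $|p_a|,|q_a|\leq\kappa$ and $A/C_0\leq R_a\leq C_0A$. Put
\[
L_a(x,y)=\frac1{a_{11}}\begin{pmatrix}1&y\end{pmatrix}a\begin{pmatrix}1\\x\end{pmatrix}=(1+xq_a)(1+yp_a)+\frac{xy}{R_a}.
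\]
Then, for all sparse families $P,P'$ and all coefficients $|\beta_a|\leq1$,
\[
\sum_{x\in P}\sum_{y\in P'}\Big|\sum_{a\in\cA}\beta_aL_a(x,y)^{i\omega}\Big|^2\ll\lambda\eta^\alpha AD.
\]
\end{proposition}

The right-hand side equals $\eta^{-\eps}AD^2$, so this is essentially square root cancellation in $a$.

To state the estimate behind it, let $1\leq R\leq A$ and let $\rho_R$ be the largest integer power of $2$ not exceeding $(R/(\lambda H))^{1/2}$. Note that $\rho_R\leq1/H$. Let $\cI_R$ be the set of half-open dyadic intervals of length $\rho_R$ that meet $[-\kappa,\kappa]$, and let $x_I$ be the centre of $I$. Given a sparse family $P$ and coefficients $c=(c_x)_{x\in P}$ with $|c_x|\leq1$, set
\[
K_{I,c}(q,q')=\sum_{x\in P\cap I}c_x\left(\frac{1+xq}{1+xq'}\right)^{i\omega}.
\]
For $C\geq1$, the \textbf{height} of a coset $\cC$ is
\[
f_C(\cC)=\sum_{h\in\cC,\ \|h\|\leq C}\max(|h_{12}|,\eta)^{-\alpha}.
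\]
Finally, for a conjugate $\Lambda$ of $\Gamma$ in $G$, define the weight
\[
F_{R,C}(q,q')=f_C\left(d(R)u(q)\,\Lambda\,u(-q')d(R)^{-1}\right).
\]

\begin{proposition}\label{p.weight}
Uniformly in $P$, $c$ and $\Lambda$,
\[
\sum_{I\in\cI_A}\int_{[-1,1]^2}|K_{I,c}|^2F_{A,C}\,dq\,dq'\ll D.
\]
\end{proposition}

We prove this by induction on the scale $R$. Each step combines local constancy with local orthogonality, a scheme familiar from Fourier restriction theory (see for instance \cite{bct06}). The dynamical input is the following.

\begin{lemma}\label{l.height}
There is $\delta=\delta(\Gamma)>0$, given by Lemma \ref{l.cosets}, such that for every coset $\cC$ and every $S\geq1$,
\[
\frac1{2S}\int_{-S}^Sf_C\big(u(s)\,\cC\,u(-s)\big)\,ds\ll1+\sum_{\substack{h\in d(S)^{-1}\cC d(S)\\ \|h-\Id\|\leq2\delta}}\max(|h_{12}|,\eta)^{-\alpha}.
\]
\end{lemma}

Inequalities of this type go back to Eskin, Margulis and Mozes \cite{emm98}, and our proof uses the polynomial non-divergence method of Margulis and Dani, as in \cite{km98}. It is given in Section \ref{s.height}. The idea of drawing cancellation from the nonlinearity of the dynamics is due to Dolgopyat \cite{dol98}. Bourgain and Dyatlov \cite{bd17} obtained such cancellation for Fuchsian groups by cutting words into blocks, as we do in Section \ref{s.main}.

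The main line of the argument is as follows.
\[
\begin{array}{c}
\text{Lemmas \ref{l.height}, \ref{l.constant}, \ref{l.orth}}\ \longrightarrow\ \text{Proposition \ref{p.weight}}\ \longrightarrow\ \text{Proposition \ref{p.product}}\\[1mm]
\longrightarrow\ \text{Theorem \ref{t.main}}\ \longrightarrow\ \text{Theorems \ref{t.zeta} and \ref{t.weyl}}.
\end{array}
\]

\section{Preliminary results}

This section collects elementary facts about cosets and about the sums $K_{I,c}$.

\subsection{Basic properties of cosets}

\begin{lemma}\label{l.cosets}
There is $\delta\in(0,\frac1{10})$, depending only on $\Gamma$, such that the following holds uniformly over all cosets $\cC$.
\begin{enumerate}
\item Every $\gamma\in\Gamma\setminus\{\Id\}$ satisfies $|\tr\gamma-2|>100\delta$.
\item At most one $h\in\cC$ satisfies $\|h-\Id\|\leq2\delta$.
\item For $R\geq1$, there are $O(R)$ elements $h\in\cC$ with $\|h\|^2\leq R$.
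\item The transposes of the elements of $\cC$ form a coset.
\item If $n,n'\in G$ are lower triangular of norm at most $2$, then $f_C(n\,\cC\,n')\ll f_{16C}(\cC)$. If $|t|\leq2\eta$, then $f_C(u(t)\,\cC)\ll f_{3C}(\cC)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first point holds for small $\delta$ because the lengths of closed geodesics are bounded below. If $h\neq h'$ lie in $\cC$, then $h^{-1}h'$ is conjugate to an element of $\Gamma\setminus\{\Id\}$, so it lies outside a fixed neighbourhood of $\Id$. This gives the second point after decreasing $\delta$. It also shows that the sets $hU$, $h\in\cC$, are disjoint for a fixed small neighbourhood $U$ of $\Id$. The third point follows, since $\{g:\|g\|^2\leq R\}$ has Haar measure $O(R)$. The fourth holds because $g^{\mathsf T}=wg^{-1}w^{-1}$, where $w$ is the rotation by $\pi/2$.

For the last point, $h\mapsto nhn'$ changes $\|h\|$ by a factor at most $16$ and $|h_{12}|$ by a factor at most $4$. The map $h\mapsto u(t)h$ changes $\|h\|$ by a factor at most $3$ and adds $th_{22}$ to $h_{12}$.
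\end{proof}

\subsection{Basic properties of the sums $K_{I,c}$}

Let $I\in\cI_R$. We attach to $I$ the coordinate $k=k_I(q)=q/(1+x_Iq)$. It satisfies
\begin{equation}\label{e.k}
1+xq=(1+x_Iq)\big(1+(x-x_I)k\big),
\end{equation}
and $\frac12\leq dk/dq\leq2$ for $|q|\leq20$. Let $\theta_t$ be the map of the $(q,q')$-plane which reads $(k,k')\mapsto(k+t,k'+t)$ in these coordinates. It depends on $I$.

For $j\geq0$ define $c^{(j)}_x=c_x\,(2(x-x_I)/\rho_R)^j$, where $I\in\cI_R$ is the interval containing $x$. These coefficients again have modulus at most $1$. Set
\[
K^*_{I,c}=\sum_{j\geq0}2^{-j}|K_{I,c^{(j)}}|^2 .
\]

\begin{lemma}\label{l.constant}
Let $I\in\cI_R$ and $z_1,z_2\in[-20,20]^2$. Then $|K_{I,c}(z_1)|^2\ll K^*_{I,c}(z_2)$ in each of the following cases:
\begin{enumerate}
\item the coordinates of $z_1$ and $z_2$ differ by at most $1/(\lambda\rho_R)$;
\item $z_1=\theta_tz_2$ with $|t|\leq1/(\lambda\rho_R^2)$.
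\end{enumerate}
\end{lemma}

\begin{proof}
Write $z_l=(q_l,q_l')$ and
\[
\psi(x)=\log\frac{1+xq_1}{1+xq_1'}-\log\frac{1+xq_2}{1+xq_2'}.
\]
We claim that $\psi(x)-\psi(x_I)\ll1/\lambda$ on the complex disc $|x-x_I|\leq\rho_R$. In the first case this holds because $\psi'\ll|z_1-z_2|$. In the second, let $(k,k')$ be the coordinates of $z_2$ and let $\zeta=x-x_I$. By \eqref{e.k},
\[
\psi(x)-\psi(x_I)=\int_0^t\left(\frac{\zeta}{1+\zeta(k+s)}-\frac{\zeta}{1+\zeta(k'+s)}\right)ds\ll|t|\rho_R^2 .
\]
This proves the claim. By Cauchy's estimates, $e^{i\omega(\psi(x)-\psi(x_I))}$ is a power series in $2(x-x_I)/\rho_R$ whose $j$-th coefficient is $O(2^{-j})$. Hence $|K_{I,c}(z_1)|\ll\sum_j2^{-j}|K_{I,c^{(j)}}(z_2)|$, and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

For an interval $\Delta$, let $3\Delta$ be the concentric interval three times as long.

\begin{lemma}\label{l.orth}
Let $I\in\cI_R$, let $\Delta\subset[-20,20]$ be an interval and let $|q'|\leq20$.
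\begin{enumerate}
\item We have $\int_\Delta|K_{I,c}(q,q')|^2dq\ll(|\Delta|+\eta^{1/2})\,\#(P\cap I)$.
\item If $1\leq R'\leq R$ and $\lambda|\Delta|\rho_{R'}\geq\frac12H^{1/2}$, then
\[
\int_\Delta|K_{I,c}(q,q')|^2dq\ll\sum_{I'\in\cI_{R'},\ I'\subset I}\int_{3\Delta}|K_{I',c}(q,q')|^2dq+|\Delta|\lambda^{-10}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Majorize $\mathbf 1_\Delta$ by a rescaled bump function $\chi_\Delta$ supported in $3\Delta$, and expand the square. The $q$-derivative of $\log\frac{1+xq}{1+x'q}$ is $(x-x')/((1+xq)(1+x'q))$. Integrating by parts, we get for every $N$
\[
\int\chi_\Delta(q)\left(\frac{1+xq}{1+x'q}\right)^{i\omega}dq\ll_N|\Delta|\left(1+\lambda|\Delta||x-x'|\right)^{-N}.
\]
For the first point, enlarge $\Delta$ if necessary so that $|\Delta|\geq\eta^{1/2}=D/\lambda$. Since $P$ is sparse, the sum over $x'$ is then $O(|\Delta|)$.

For the second point, take $N$ large in terms of $\eps$. The pairs $x,x'$ whose intervals in $\cI_{R'}$ are neither equal nor adjacent contribute $O(|\Delta|\lambda^{-10})$ in total. For the remaining pairs of intervals use $2|K_{I',c}K_{I'',c}|\leq|K_{I',c}|^2+|K_{I'',c}|^2$.
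\end{proof}

\section{Proof of Propositions \ref{p.weight} and \ref{p.product}}

In this section we take Lemma \ref{l.height} for granted.

\begin{proof}[Proof of Proposition \ref{p.weight}]
Write $Q_r=[-r,r]^2$ and
\[
\cE(R,C,r)=\sup_c\sum_{I\in\cI_R}\int_{Q_r}|K_{I,c}|^2F_{R,C}.
\]
We shall prove that for $r\leq10$,
\begin{align}
\cE(R,C,r)&\ll D+\cE(R/H,\,96,\,r+4H/R)&&\text{if }H\leq R\leq A,\label{e.step}\\
\cE(R,C,r)&\ll D&&\text{if }1\leq R\leq A\text{ and }R<H.\label{e.base}
\end{align}
Start from $R=A$ and $r=1$. After at most $1/\eps$ applications of \eqref{e.step} we reach the range of \eqref{e.base}. The increments $4H/R$ form a geometric progression with sum at most $8$, so $r$ stays below $10$. Thus the two inequalities imply the proposition.

\emph{Step 1: averaging along $\theta_t$.} Put $S=\min(H,R)$ and $\tau=S/R\leq1$. Then $\tau\leq1/(\lambda\rho_R^2)$. Fix $I\in\cI_R$. For $|t|\leq\tau$, the map $\theta_t$ has Jacobian $\asymp1$ and moves each coordinate by at most $2\tau$. Change variables by $\theta_t$, apply the second case of Lemma \ref{l.constant}, and average over $t$. This gives
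\begin{equation}\label{e.average}
\int_{Q_r}|K_{I,c}|^2F_{R,C}\ll\int_{Q_{r+2\tau}}K^*_{I,c}\,\overline F,\qquad\overline F(z)=\frac1{2\tau}\int_{-\tau}^\tau F_{R,C}(\theta_tz)\,dt.
\end{equation}

\emph{Step 2: the averaged weight.} With $k=k_I(q)$ we have the matrix identity
\[
u(q)=n(q)\,u(k)\,v(-x_I),\qquad n(q)=\begin{pmatrix}1+x_Iq&0\\x_I&(1+x_Iq)^{-1}\end{pmatrix}.
\]
For every $R'\geq1$, the matrix $d(R')n(q)d(R')^{-1}$ and its inverse are lower triangular of norm at most $2$. Given $z=(q,q')\in Q_{12}$ with coordinates $(k,k')$, put
\[
\cC_{R'}=d(R')u(k)\,\Lambda_I\,u(-k')d(R')^{-1},\qquad\Lambda_I=v(-x_I)\Lambda v(x_I).
\]
The last point of Lemma \ref{l.cosets} gives
\[
F_{R,C}(\theta_tz)\ll f_{16C}\big(u(Rt)\,\cC_R\,u(-Rt)\big),\qquad f_2(\cC_{R'})\ll F_{R',32}(z).
\]
Since $R\tau=S$ and $d(S)^{-1}\cC_Rd(S)=\cC_{R/S}$, Lemma \ref{l.height} yields
\begin{equation}\label{e.Fbar}
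\overline F(z)\ll1+\sum_{h\in\cC_{R/S},\ \|h-\Id\|\leq2\delta}\max(|h_{12}|,\eta)^{-\alpha}.
\end{equation}
By the first point of Lemma \ref{l.orth}, the constant term contributes $O(\#P)=O(D)$ to the sum of \eqref{e.average} over $I$.

\emph{Step 3: proof of \eqref{e.base}.} Here $R/S=1$. An element $h$ occurring in \eqref{e.Fbar} equals $u(k)\gamma u(-k')$ with $\gamma\in\Lambda_I$. Then $\tr\gamma=\tr h+(k'-k)h_{21}$ is within $100\delta$ of $2$. So $\gamma=\Id$ and $h_{12}=k-k'$. It follows that
\[
\overline F(z)\ll1+\max(|q-q'|,\eta)^{-\alpha}.
\]
Decompose dyadically according to the size $t\in[\eta,24]$ of $\max(|q-q'|,\eta)$, and use the first point of Lemma \ref{l.orth}. Since $\alpha<\frac12$,
\[
\cE(R,C,r)\ll D+D\sum_{t\text{ dyadic}}t^{-\alpha}(t+\eta^{1/2})\ll D.
\]

\emph{Step 4: proof of \eqref{e.step}.} Here $S=H$. Put $R'=R/H=1/\tau$. By \eqref{e.average}, \eqref{e.Fbar} and the definition of $K^*_{I,c}$,
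\[
\cE(R,C,r)\ll D+\sup_c\sum_{I\in\cI_R}\int_{Q_{r+2\tau}}|K_{I,c}|^2F_{R',32}.
\]
It remains to replace $\cI_R$ by $\cI_{R'}$. Fix $q'$ and tile the $q$-axis by intervals $\Delta$ of length $\eta/R'\leq\tau$. By the last point of Lemma \ref{l.cosets},
\[
\sup_{q\in\Delta}F_{R',32}(q,q')\ll\inf_{q\in3\Delta}F_{R',96}(q,q').
\]
Moreover, by \eqref{e.param},
\[
\lambda|\Delta|\rho_{R'}\geq\frac12\left(\frac{\lambda\eta^2}{R'H}\right)^{1/2}=\frac12\left(\frac A{R'}\right)^{1/2}\geq\frac12H^{1/2}.
\]
So the second point of Lemma \ref{l.orth} applies to each $\Delta$ that meets $[-r-2\tau,r+2\tau]$. The corresponding intervals $3\Delta$ have bounded overlap and lie in $[-r-4\tau,r+4\tau]$. The error terms add up to $O(1)$, because $F_{R',32}\ll\eta^{-\alpha}\leq\lambda$ and $\#\cI_R\ll\lambda$. Summing over $\Delta$ and $I$ and integrating in $q'$ gives \eqref{e.step}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.product}]
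Let $\rho=\rho_A\asymp\eta/H$. We have
\[
L_a(x,y)=(1+yp_a)\big(1+xq_a(y)\big)=(1+xq_a)\big(1+yp_a(x)\big),
\]
where
\[
q_a(y)=q_a+\frac{y}{R_a(1+yp_a)},\qquad p_a(x)=p_a+\frac{x}{R_a(1+xq_a)}.
\]

\emph{Step 1: separating $x$ from $y$.} Let $I,J\in\cI_A$ have centres $x_I,y_J$. For complex $|x|,|y|\leq\frac12$ we have $\partial_x\partial_y\log L_a=1/(R_aL_a^2)\ll1/A$. Hence
\[
\log L_a(x,y)=\log L_a(x,y_J)+\log L_a(x_I,y)-\log L_a(x_I,y_J)+E_a(x,y),
\]
where $E_a$ is holomorphic and $O(\rho^2/A)=O(1/\lambda)$ for $|x-x_I|,|y-y_J|\leq\rho$. Therefore $e^{i\omega(E_a-E_{a'})}$ is a power series in $2(x-x_I)/\rho$ and $2(y-y_J)/\rho$, with coefficients $O(2^{-j-j'})$ in bidegree $(j,j')$.

Expand the square in the proposition, split the sum over $(x,y)$ according to $(I,J)$, and insert this series. Let $K'$ denote the sums $K$ formed with $P'$, and take $c\equiv1$. The left-hand side of the proposition is
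\[
\ll\sum_{j,j'\geq0}2^{-j-j'}\sum_{I,J}\sum_{a,a'}\left|K_{I,c^{(j)}}\big(q_a(y_J),q_{a'}(y_J)\big)\right|\left|K'_{J,c^{(j')}}\big(p_a(x_I),p_{a'}(x_I)\big)\right|.
\]
Transposition exchanges $p_a$ with $q_a$ and takes cosets to cosets. So by the Cauchy--Schwarz inequality it is enough to prove that, for all coefficients $|c_x|\leq1$,
\begin{equation}\label{e.Sigma}
\Sigma:=\sum_{I,J}\sum_{a,a'}\left|K_{I,c}\big(q_a(y_J),q_{a'}(y_J)\big)\right|^2\ll\lambda\eta^\alpha AD.
\end{equation}

\emph{Step 2: from the sum to an integral.} Since $\eta/A\leq1/(\lambda\rho)$, the first case of Lemma \ref{l.constant} gives
\[
\Sigma\ll\left(\frac A\eta\right)^2\sum_I\int_{[-1,1]^2}K^*_{I,c}\,\nu ,
\]
where $\nu(q,q')$ is the number of triples $(a,a',J)$ such that
\begin{equation}\label{e.triple}
|q-q_a(y_J)|\leq\eta/A,\qquad|q'-q_{a'}(y_J)|\leq\eta/A.
\end{equation}
If \eqref{e.triple} holds, then $|q-q_a|\ll1/A$, so the matrix
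\[
a\,u(-q)d(A)^{-1}=v(p_a)\,d(R_a/A)\,u\big(A(q_a-q)\big)
\]
is bounded. By Lemma \ref{l.cosets} this leaves $O(1)$ choices for $a$, and likewise for $a'$. The derivative of $q_a(y)$ is $\asymp1/A$, so for each $a$ the point $y_J$ lies in an interval of length $O(\eta)$. This leaves $O(H)$ choices for $J$. Hence $\nu\ll H$.

Next, the first row of $u(y_J)a$ is $R_a^{1/2}(1+y_Jp_a)\,(1,q_a(y_J))$. So under \eqref{e.triple}, the bounded matrices
\[
h=u(y_J)\,a\,u(-q)d(A)^{-1},\qquad h'=u(y_J)\,a'u(-q')d(A)^{-1}
\]
have upper right entries $O(\eta)$. The same is then true of
\[
h^{-1}h'=d(A)u(q)\,a^{-1}a'\,u(-q')d(A)^{-1}.
\]
If $\cA\subset g_1\Gamma g_2$, then $a^{-1}a'$ lies in $\Lambda=g_2^{-1}\Gamma g_2$. Thus $F_{A,C}\gg\eta^{-\alpha}$ on the support of $\nu$, for a suitable constant $C$. We conclude that $\nu\ll H\eta^\alpha F_{A,C}$. Proposition \ref{p.weight} now gives
\[
\Sigma\ll(A/\eta)^2H\eta^\alpha D=\lambda\eta^\alpha AD,
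\]
which is \eqref{e.Sigma}.
\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.main}

We keep the parameters \eqref{e.param}. We first write $W_\varphi(T,\lambda)$ as a sum over pairs of group elements, then arrange the longer elements into product sets, and finally apply Proposition \ref{p.product}. In this section, constants may also depend on finitely many derivatives of $\varphi$.

\begin{proof}[Proof of Theorem \ref{t.main}]
\emph{Step 1: cutting a geodesic in two.} Fix $\chi\in C_c^\infty(G)$ with $\chi(-g)=\chi(g)$ and $\sum_{\gamma\in\Gamma}\chi(\gamma g)=1$. An element $\gamma\in\Gamma$ with $\tr\gamma>2$ can be written $\gamma=g_\gamma d(e^{\ell_\gamma})g_\gamma^{-1}$, where $g_\gamma\in G$ is unique up to right multiplication by a diagonal matrix. The centralizer of $\gamma$ in $\Gamma$ is generated by $-\Id$ and a primitive element. Unfolding therefore gives
\[
\sum_{\gamma'\text{ conjugate to }\gamma\text{ in }\Gamma}\ \int_\R\chi\big(g_{\gamma'}d(e^s)\big)\,ds=\frac{\ell^0_\gamma}{2}.
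\]
Insert $1=\sum_{b\in\Gamma}\chi(b^{-1}g_{\gamma'}d(e^s)d(B))$ in the integral and write $\gamma'=ba$. With $\ell=\ell_{ba}$, $g=g_{ba}$ and $g'=b^{-1}g\,d(B)$, we obtain
\begin{equation}\label{e.unfold}
W_\varphi(T,\lambda)=\sum_{\substack{a,b\in\Gamma\\ \tr(ba)>2}}\frac{\varphi(\ell-T)e^{i\lambda\ell}}{\sinh(\ell/2)}\,\Theta,\qquad\Theta=\int_\R\chi\big(g\,d(e^s)\big)\chi\big(g'd(e^s)\big)\,ds.
\end{equation}

Put $\tilde a=A^{-1/2}a$ and $\tilde b=B^{-1/2}b$. Let $\mathcal U$ be the open set of pairs $(\tilde b,\tilde a)$ of real $2\times2$ matrices such that $\tilde b\tilde a$ has real eigenvalues $\mu>|\mu'|$. For the terms of \eqref{e.unfold} we have $\mu=e^{(\ell-T)/2}$ and $g^{-1}\tilde b\tilde ag=\operatorname{diag}(\mu,\mu')$. With $e_1=(1,0)^{\mathsf T}$, we also have
\[
g'e_1=\mu^{-1}\tilde a\,g\,e_1,\qquad e_1^{\mathsf T}g'^{-1}=e_1^{\mathsf T}g^{-1}\tilde b .
\]
These two formulas give the four entries of $g'$, and they define an element of $G$ at every point of $\mathcal U$. Multiplying $g$ on the right by a diagonal matrix multiplies $g'$ by the same matrix. So $\Theta$ is the restriction of a smooth function on $\mathcal U$ which does not depend on $T$ or $\lambda$. Hence
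\begin{equation}\label{e.Omega}
W_\varphi(T,\lambda)=e^{(i\lambda-\frac12)T}\sum_{a,b}\Omega(\tilde b,\tilde a)\,\mu^{i\omega},\qquad\Omega=\frac{2\varphi(2\log\mu)\,\Theta}{\mu-\mu'}\in C^\infty(\mathcal U).
\end{equation}

In a non-zero term we may take $g,g'\in\operatorname{supp}\chi$, and then $b=g\,d(B)g'^{-1}$ and $a=g'd(\mu^2A)g^{-1}$. So, with $E=\operatorname{diag}(1,0)$, the pair $(\tilde b,\tilde a)$ lies within $O(1/A)$ of the compact set
\[
\left\{(gEg'^{-1},\ \mu g'Eg^{-1}):\ g,g'\in\operatorname{supp}\chi,\ e^{-1}\leq\mu\leq e\right\}\subset\mathcal U .
\]
By a fixed finite partition of unity, we may assume that $\Omega$ is compactly supported near one point of this set, with parameters $g_0,g_0',\mu_0$. Replace $b$ by $g_0^{-1}bg_0'$ and $a$ by $g_0'^{-1}ag_0$. This preserves $\mu$. Now $b$ runs over the coset $g_0^{-1}\Gamma g_0'$, $a$ runs over $g_0'^{-1}\Gamma g_0$, and $\Omega$ is supported in a product $U_1\times U_2$ of small balls around $E$ and $\mu_0E$.

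Let $\mathcal B$ and $\cA$ be the sets of those $b$ and $a$ with $\tilde b\in U_1$ and $\tilde a\in U_2$. If the balls are small enough, $\cA$ satisfies the hypotheses of Proposition \ref{p.product}, and each $b\in\mathcal B$ has the form
\[
b=v(x_b)d(R_b)u(y_b),\qquad|x_b|,|y_b|\leq\kappa,\qquad R_b\asymp B.
\]
Lemma \ref{l.cosets} gives $\#\mathcal B\ll B$.

\emph{Step 2: product sets.} Since $\Gamma$ is cocompact, for each $b\in\mathcal B$ we can choose $k_1,k_2$ in a fixed compact subset of $G$ such that
\[
b_1:=v(x_b)d(D)k_1\in g_0^{-1}\Gamma,\qquad b_2:=k_2d(D)u(y_b)\in\Gamma g_0'.
\]
Then $b=b_1mb_2$ with $m=k_1^{-1}d(R_b/D^2)k_2^{-1}\in\Gamma$. As $B/D^2=\eta^{-1/2}$, the element $m$ takes $O(\eta^{-1/2})$ values.

Fix $m$. If $b=b_1mb_2$ and $b'=b_1mb_2'$ have the same first factor, then
\[
(R_bR_{b'})^{1/2}|x_b-x_{b'}|=|\det(be_1,b'e_1)|=|\det(b_2e_1,b_2'e_1)|\ll D,
\]
so $|x_b-x_{b'}|\ll D/B=1/\lambda$. For each first factor $b_1$ that occurs with $m$, choose one of the corresponding points $x_b$ and call it $x(m,b_1)$. These points form a family $P_m$ indexed by $b_1$.

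If two members $x,x'$ of $P_m$ are within $1/D$ of each other, then their indices satisfy
\[
b_1^{-1}b_1'=k_1^{-1}v\big(D(x'-x)\big)k_1',
\]
which is a bounded element of $\Gamma$. So $P_m$ is sparse. Arguing with rows in place of columns, we get a sparse family $P'_m$ of points $y(m,b_2)$. The map $b\mapsto(m,b_1,b_2)$ is injective, and
\begin{equation}\label{e.round}
(x_b^*,y_b^*):=\big(x(m,b_1),y(m,b_2)\big)=(x_b,y_b)+O(1/\lambda).
\end{equation}

\emph{Step 3: conclusion.} The matrix $\tilde b$ is within $O(1/B)$ of the rank one matrix $\tilde b_{11}(1,x_b)^{\mathsf T}(1,y_b)$. When $\tilde b$ is replaced by this matrix, $\mu$ becomes $\tilde b_{11}\tilde a_{11}L_{\tilde a}(x_b,y_b)$. Here $L_{\tilde a}$ is defined for all $\tilde a\in U_2$ by the first formula in Proposition \ref{p.product}. The function $\mu$ is smooth on $\mathcal U$ and $B\geq\lambda$. So by \eqref{e.round}, the functions
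\[
\tilde a\longmapsto\Omega(\tilde b,\tilde a)\left(\frac{\mu(\tilde b,\tilde a)}{\tilde b_{11}\tilde a_{11}L_{\tilde a}(x_b^*,y_b^*)}\right)^{i\omega}
\]
are supported in $U_2$, and their derivatives are bounded uniformly in $b$ and $\lambda$. Fourier inversion on $\R^4$ gives
\[
\Big|\sum_{a\in\cA}\Omega(\tilde b,\tilde a)\mu^{i\omega}\Big|\ll\int_{\R^4}\Big|\sum_{a\in\cA}\beta_a(\xi)L_a(x_b^*,y_b^*)^{i\omega}\Big|\frac{d\xi}{(1+|\xi|)^5},
\]
where $\beta_a(\xi)=\tilde a_{11}^{\,i\omega}e^{i\xi\cdot\tilde a}$ has modulus one and does not depend on $b$.

Sum over $b$, use the Cauchy--Schwarz inequality, and apply Proposition \ref{p.product} to each pair $P_m,P_m'$. This gives
\[
\Big|\sum_{a,b}\Omega(\tilde b,\tilde a)\mu^{i\omega}\Big|\ll B^{1/2}\left(\eta^{-1/2}\cdot\lambda\eta^\alpha AD\right)^{1/2}=e^{T/2}\lambda\,\eta^{\alpha/2}.
\]
By \eqref{e.Omega}, \eqref{e.param} and the bound $\eta\geq\lambda^{-1/2}$,
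\[
W_\varphi(T,\lambda)\ll\lambda^{1+\eps/4}\eta^{1/4}=\lambda^{1+\eps/4}\left(\frac{He^T}{\lambda^3}\right)^{1/10}\leq\lambda^{7/10+\eps}e^{T/10}.\qedhere
\]
\end{proof}

\section{Non-divergence along horocycles}\label{s.height}

It remains to prove Lemma \ref{l.height}. Besides Lemma \ref{l.cosets}, we need one fact about a real polynomial $p\neq0$ of degree at most two on a bounded interval $L$. If the set $\{s\in L:|p(s)|\leq t\}$ has measure $l$, it contains three points at mutual distances at least $l/3$. Lagrange interpolation at these points gives $\sup_L|p|\ll t(|L|/l)^2$, that is, $l\ll|L|(t/\sup_L|p|)^{1/2}$. Since $\alpha<\frac12$, it follows that for every $t\geq0$,
\begin{equation}\label{e.poly}
\int_L\max(|p(s)|,t)^{-\alpha}ds\ll|L|\max\Big(\sup_L|p|,\,t\Big)^{-\alpha}.
\end{equation}
For $t>0$ this also holds when $p=0$.

\begin{proof}[Proof of Lemma \ref{l.height}]
For $h\in\cC$ write $h^s=u(s)hu(-s)$. Its entries are polynomials in $s$ of degree at most two, and
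\begin{equation}\label{e.shear}
h^s_{12}=h_{12}+s(h_{22}-h_{11})-s^2h_{21}.
\end{equation}
Let $V_h=\{s\in[-S,S]:\|h^s-\Id\|<\delta\}$. By the second point of Lemma \ref{l.cosets}, these sets are pairwise disjoint. Call $h$ \textbf{trapped} if $V_h$ or $V_{-h}$ is all of $[-S,S]$, and \textbf{free} otherwise.

\emph{Trapped elements.} There is at most one trapped pair $\pm h$. Choose the sign so that $V_h=[-S,S]$. Evaluating \eqref{e.shear} at $s=0$ and $s=\pm S$ gives $|h_{21}|\leq2\delta/S^2$. Hence $h'=d(S)^{-1}hd(S)$ satisfies $\|h'-\Id\|\leq2\delta$ and $|h'_{12}|\leq|h_{12}|$. By \eqref{e.poly}, the pair contributes to the average at most a constant times
\[
\max(|h_{12}|,\eta)^{-\alpha}\leq\max(|h'_{12}|,\eta)^{-\alpha}.
\]
This is a term of the sum in the lemma.

\emph{Free elements.} Define
\[
w(s)=\min\Big(\delta,\ \inf_{h\text{ free}}\|h^s-\Id\|\Big).
\]
Let $h$ be free and let $L$ be a connected component of $V_h$. Since $V_h\neq[-S,S]$, some entry of $h^s-\Id$ has modulus $\delta$ at an endpoint of $L$. On $L$ we have $w(s)=\|h^s-\Id\|$, so \eqref{e.poly} applied to that entry gives $\int_Lw^{-\alpha}\ll|L|$. These components are disjoint, and $w=\delta$ outside their union. Therefore
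\begin{equation}\label{e.w}
\int_{-S}^Sw(s)^{-\alpha}ds\ll S.
\end{equation}

Now divide $[-S,S]$ into intervals $L$ of length between $1$ and $2$. By the third point of Lemma \ref{l.cosets}, for each $L$ only $O(1)$ elements $h\in\cC$ satisfy $\|h^s\|\leq C$ somewhere on $L$. Let $h$ be a free one, let $s_0\in L$ be arbitrary, and put $g=h^{s_0}$. By \eqref{e.shear} applied to $g$,
\[
\sup_{s\in L}|h^s_{12}|\gg\max\big(|g_{12}|,\ |g_{21}|,\ |g_{11}-g_{22}|\big).
\]
If this maximum is a small number $t$, then $\det g=1$ gives $(g_{11}+g_{22})^2=4+O(t^2)$, so $g$ is within $O(t)$ of $\Id$ or of $-\Id$. Both $h$ and $-h$ are free, so in all cases the maximum is $\gg w(s_0)$.

By \eqref{e.poly}, the free elements thus contribute $O(w(s_0)^{-\alpha})$ to $\int_Lf_C(u(s)\,\cC\,u(-s))\,ds$. Since $s_0\in L$ was arbitrary, this contribution is $O(\int_Lw^{-\alpha})$. Summing over $L$ and using \eqref{e.w}, we find that the free elements contribute $O(1)$ to the average.
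\end{proof}

\end{document}
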